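\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}{\par\noindent{\bf Proof:}\ }{\hfill\rule{2mm}{2mm}\par\medbreak}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}

\title{\sc Stable junctions of segregated densities in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the points of $\R^N$ where $h$ segregated densities meet like the cones over the facets of a regular simplex. For every $N$ and every $h\le N+1$ we prove that such a junction persists under perturbation, that its blow--up is unique, and that the surrounding free boundary is a $C^{1,\gamma}$ image of the model. No other junction with convex polyhedral cells is stable in this sense. We also show that the simplicial partition of a sphere is a strict local minimizer, up to rotations, of the largest first eigenvalue. The proofs rest on a classification of the Jacobi fields of low degree.
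\end{abstract}

\section{Introduction}

Strong competition drives diffusing densities into disjoint habitats. Conti, Terracini and Verzini \cite{ctv} described the resulting states $U=(u_1,\dots,u_k)$ by the conditions
$$u_i\ge0,\qquad u_iu_j=0\ \ (i\ne j),\qquad -\Delta u_i\le f_i(x,u_i),\qquad -\Delta\widehat u_i\ge\widehat f(x,\widehat u_i),$$
where $\widehat u_i=u_i-\sum_{j\ne i}u_j$. This class, called $\cS$, contains the eigenfunctions of optimal spectral partitions and the harmonic maps into a star--shaped tree. They proved that its elements are Lipschitz continuous. In the plane, for connected supports, they also described the multiple points: these are isolated, the densities meet there with equal angles, and $U$ has an asymptotic expansion. This paper concerns the multiple points in higher dimension.

In $\R^N$ one expects up to $N+1$ densities to meet, as the cells of a foam do. The natural model for $h$ densities is the partition
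$$D_i=\{x_i>x_j\ \mbox{ for all }j\ne i\},\qquad i=1,\dots,h,$$
where each cell carries its positive harmonic function with zero boundary values. We call this state the {\it simplicial junction} of order $h$, and we denote its degree of homogeneity by $\alpha_h$. The first cases are the hyperplane, the triple junction and the tetrahedral junction, with $\alpha_2=1$, $\alpha_3=3/2$ and $\alpha_4\approx1.82$. These are the three configurations of Plateau's laws for soap films \cite{taylor,ces}.

In every dimension the free boundary is a regular hypersurface outside a closed set of codimension two \cite{gs,cl,tt}. This set is rectifiable \cite{alper}, and $U$ vanishes on it to order at least $3/2$ \cite{st}. Its local structure was understood only recently near the first two singular models. Ognibene and Velichkov \cite{ov} treated the triple junction (see also \cite{dss1}), and De Silva, Savin and Shahgholian \cite{dss2} the tetrahedral one. For $h=3$ the linearized problem can be solved explicitly. For $h=4$ its solutions are counted in \cite{dss2} by comparison with harmonic polynomials, using that $\alpha_4<2$. This argument stops there, since $\alpha_5>2$ by \cite{rt} and $\alpha_h\to\infty$.

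Our main result, Theorem \ref{main}, covers all orders in all dimensions. If a state is $\eps$--close to a simplicial junction, then its free boundary, with all its strata, is the image of the model under a diffeomorphism which is $C\eps$--close to the identity in $C^{1,\gamma}$. At each of its points $U$ has an asymptotic expansion with a simplicial leading term. Conversely, a junction with convex polyhedral cells which has this stability property is simplicial (Theorem \ref{converse}). These two statements give the form of Plateau's laws for segregated densities in $\R^N$. We also prove that the simplicial partition of the sphere is a strict local minimizer of the largest first eigenvalue (Theorem \ref{sphere}). This is the local version, in all dimensions, of the tetrahedral conjecture of \cite{hht}. We do not prove global minimality, and we do not exclude stable junctions with curved interfaces.

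The main step is Theorem \ref{nondeg}: every homogeneous solution of the linearized problem of degree at most $\alpha_h$ comes from a symmetry of the equations. No formula is available for $\alpha_h$ or for the model. Moreover the linearized problem has no maximum principle, because its solutions change sign around each triple junction. We recover one on a single interface. A reflection positivity inequality separates the three interfaces at each triple junction, and the remaining nonlocal operator has a strict supersolution, produced by a rotation. Only two representations of the symmetric group escape this argument. One is a scalar problem with a positive solution, and the other is reduced to it by taking a curl.

Several ingredients are borrowed. The linearization by two--valued harmonic functions appears in \cite{ov,dss2}; see \cite{tw} for their spectral theory on $S^2$. The improvement of flatness by means of the subharmonic distance between two states, and the use of the sign of a rotation field in Lemma \ref{rot}, come from \cite{dss1,dss2}. Dirichlet--to--Neumann forms were applied to the stability of partitions in \cite{bccm}, and reflection positivity is a standard idea of statistical mechanics \cite{fils}. The link between the frequency and minimal partitions of the sphere is used in \cite{st,ov}.

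Section \ref{not} fixes the notation. In Section \ref{lin} we introduce the linearized problem and state the classification, which is proved in Section \ref{class}. Section \ref{reg} contains the regularity theory. Section \ref{cons} deals with partitions of the sphere and with the converse statement.

\section{Assumptions and notation}\label{not}

Let $N\ge2$ and $k\ge2$. We write $|U|=\sum_iu_i$ and $d(U,W)=\sum_i|u_i-w_i|$.

\begin{defin}\rm
For $\Lambda\ge0$, the class $\cS_\Lambda(O)$ consists of the $k$--tuples of nonnegative functions $u_i\in C(O)\cap H^1_{\rm loc}(O)$ such that $u_iu_j=0$ for $i\ne j$ and
$$-\Delta u_i\le\Lambda|U|,\qquad-\Delta\widehat u_i\ge-\Lambda|U|\qquad\mbox{in }O.$$
We set $I_U(z)=\{i:z\in\overline{\{u_i>0\}}\}$. Its cardinality is the {\it multiplicity} of $z$.
\end{defin}

The reaction terms of \cite{ctv} are Lipschitz and vanish at zero, so the class $\cS$ is contained in some $\cS_\Lambda$. If $U\in\cS_\Lambda$, $t>0$ and $R$ is orthogonal, then $tU(z_0+rR\,\cdot)\in\cS_{\Lambda r^2}$.

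The next fact is known for $\Lambda=0$; see \cite{gs,wz,dss1}.

\begin{lemma}\label{distance}
If $U\in\cS_\Lambda(O)$ is bounded and $W\in\cS_0(O)$, then $\Delta\, d(U,W)\ge-\Lambda\sup|U|$.
\end{lemma}
\begin{proof}
on the open set $\{u_i>w_i\}$ we have $d=u_i-\widehat w_i$, and on $\{w_i>u_i\}$ we have $d=w_i-\widehat u_i$. Hence the inequality holds in $\{d>0\}$. Since $d$ is continuous and nonnegative, it holds in $O$.
\end{proof}

Fix $2\le h\le\min\{k,N+1\}$ and let $H=\{x\in\R^h:\sum x_i=0\}$. We write the points of $\R^N=H\times\R^{N-h+1}$ as $z=(x,y)$, and we set $\Pi z=x$. The {\it spine} is $\{x=0\}$. Let $I(x)$ be the set of indices at which $x_i$ is largest, and put
$$D_i=\{I(x)=\{i\}\},\qquad\Gamma_{ij}=\{I(x)=\{i,j\}\},\qquad\Sigma=\{\sharp I(x)\ge3\}.$$
The set $\Sigma$ has codimension two, hence zero capacity. The distance from $\Sigma$ is comparable to the difference between the largest and the third largest of the $x_i$. A permutation $\pi$ acts by $\pi e_i=e_{\pi(i)}$, and $\sigma_{ij}$ is the reflection exchanging $x_i$ and $x_j$.

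Let $S$ be the unit sphere and $\Omega_i=D_i\cap S$. Write the first Dirichlet eigenvalue of $\Omega_i$ as $\lambda=\alpha(\alpha+N-2)$ with $\alpha=\alpha_h>0$. Let $v_i$ be the $\alpha$--homogeneous extension of the positive eigenfunction with maximum $1$, extended by zero outside $D_i$. It is harmonic in $D_i$ and independent of $y$. The simplicial junction is
$$V=V^h=(v_1,\dots,v_h,0,\dots,0).$$
Since $v_i-v_j$ is harmonic across $\Gamma_{ij}$, we have $V\in\cS_0(\R^N)$.

The cells are convex. Comparison with a half--space therefore shows that a harmonic function $u$ in $D_i$ vanishing on $\partial D_i$ satisfies, locally,
\begin{equation}\label{lip}
\sup_{D_i\cap B_{r/2}(z)}|\nabla u|\le\frac Cr\sup_{D_i\cap B_r(z)}|u|.
\end{equation}
The cell $D_i$ also lies in each wedge $\{x_i>x_j,\ x_i>x_l\}$, whose opening is $2\pi/3$. Thus $v_i\le C\dist(\cdot,\Sigma)^{3/2}$ on bounded sets. By \eqref{lip}, $\nabla v_i$ is continuous in $\overline{D_i}$ and vanishes on $\Sigma$. By the Hopf lemma,
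\begin{equation}\label{q}
\nabla v_i=q\,(e_i-e_j)\qquad\mbox{on }\Gamma_{ij},
\end{equation}
where the function $q$ is positive and invariant under permutations.

\section{The linearized problem}\label{lin}

\begin{defin}\rm
A {\it Jacobi field} in an open set $O$ is an $h$--tuple of harmonic functions $\varphi_i:D_i\cap O\to\R$, bounded on compact subsets of $O$, with the following property: for $i\ne j$, the function equal to $\varphi_i$ in $D_i$ and to $-\varphi_j$ in $D_j$ extends harmonically across $\Gamma_{ij}$.
\end{defin}

Since $\Sigma$ has zero capacity, the modulus $|\varphi|$ of a Jacobi field is subharmonic in $O$, and $\varphi$ satisfies the Caccioppoli inequality.

Let $\cH$ be the space of $h$--tuples $w_i\in H^1(\Omega_i)$ such that $w_i+w_j=0$ on $\Gamma_{ij}\cap S$. The elements which vanish near $\Sigma$ are dense in $\cH$. The Dirichlet integral on $\cH$ has an $L^2$--orthonormal basis of eigenfunctions $\psi_m$, with eigenvalues $\beta_m(\beta_m+N-2)$, where $0\le\beta_m\to\infty$. Each $\psi_m$ is bounded, because $|\psi_m|$ is a subsolution. Hence $r^{\beta_m}\psi_m$ is a Jacobi field. By separation of variables, every Jacobi field in $B_1$ is a series $\sum c_mr^{\beta_m}\psi_m$.

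\begin{teo}\label{nondeg}
Let $\varphi\ne0$ be a Jacobi field in $\R^N$, homogeneous of degree $\beta\le\alpha$. Then one of the following holds:
\begin{itemize}
\item[(i)] $\beta=\alpha-1$ and $\varphi=b\cdot\nabla V$, with $b\in H$;
\item[(ii)] $\beta=\alpha$ and $\varphi=cV+Az\cdot\nabla V$, with $c\in\R$ and $A$ skew--symmetric.
\end{itemize}
\end{teo}

We postpone the proof and derive the consequence that we need. Near a point off the spine, $V$ is a junction of lower order which is flat but not homogeneous. This leads to a larger family of models.

\begin{defin}\rm
For $K\ge1$, the family $\cF_h(K)$ consists of the continuous $W=(w_1,\dots,w_h,0,\dots,0)$ in $B_2$ such that $w_i$ is harmonic in $D_i\cap B_2$,
$$K^{-1}v_i\le w_i\le Kv_i,\qquad w_{\pi(i)}\circ\pi=w_i\quad\mbox{for every permutation }\pi.$$
\end{defin}

Each $W\in\cF_h(K)$ belongs to $\cS_0(B_2)$. By \eqref{lip}, $|\nabla W|\le CK|x|^{\alpha-1}$ in $B_{3/2}$, and the family is compact for locally uniform convergence. It is preserved by $W\mapsto r^{-\alpha}W((0,y)+r\,\cdot)$ when $|y|+2r\le2$. Both $W$ and $(b+Az)\cdot\nabla W$ are Jacobi fields.

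We fix $\gamma\in(0,1/2]$ so that, for every $h\le N+1$, no $\beta_m$ lies in $(\alpha_h,\alpha_h+2\gamma)$.

\begin{coro}\label{expansion}
Let $W\in\cF_h(K)$ and let $\varphi$ be a Jacobi field in $B_1$ with $|\varphi|\le1$. There are $c$, $b$ and a skew--symmetric $A$, all bounded by $C=C(N,K)$, such that
$$|\varphi-cW-(b+Az)\cdot\nabla W|\le C|z|^{\alpha+2\gamma}\qquad\mbox{in }B_{1/2}.$$
Moreover $W=\kappa V+O(|z|^{\alpha+2\gamma})$ for some $\kappa\in[K^{-1},K]$.
\end{coro}
\begin{proof}
let $P\varphi$ be the part of the series of $\varphi$ of degree at most $\alpha$. Parseval's identity and the subharmonicity of $|\varphi-P\varphi|$ give $|\varphi-P\varphi|\le C|z|^{\alpha+2\gamma}$.

The field $PW$ has degree $\alpha$ and is invariant under permutations. After averaging, the matrix $A$ given by Theorem \ref{nondeg} commutes with all permutations. Such a skew matrix acts on $y$ only, so $PW=\kappa V$. This proves the last assertion. By \eqref{lip}, $\nabla(W-\kappa V)=O(|z|^{\alpha-1+2\gamma})$. Therefore
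$$P(Az\cdot\nabla W)=\kappa\,Az\cdot\nabla V,\qquad P(b\cdot\nabla W)=\kappa\,b\cdot\nabla V+\chi_b,$$
where $\chi_b$ has degree $\alpha$ and is bounded by $C|b|$. By Theorem \ref{nondeg} we can choose first $b$, and then $c$ and $A$, so that $P(cW+(b+Az)\cdot\nabla W)=P\varphi$.
\end{proof}

\section{Classification of the Jacobi fields}\label{class}

For $h=2$ the Jacobi fields are the harmonic functions, and Theorem \ref{nondeg} is clear. For $h\ge3$ it is enough to prove it in $H$. Indeed, the difference quotients in $y$ of a Jacobi field are bounded in $L^2_{\rm loc}$, hence locally bounded. So its $y$--derivatives are Jacobi fields. Jacobi fields of negative degree vanish, and thus $\varphi$ is a polynomial in $y$. Its leading coefficients are homogeneous Jacobi fields in $H$, which have degree at least $\alpha-1$. Hence $\varphi$ is affine in $y$, and all its coefficients are Jacobi fields in $H$. Finally, $y_l\,b\cdot\nabla V$ is generated by a rotation.

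For $h=3$ the homogeneous fields in the plane $H$ are the combinations of $r^\beta\cos\beta\theta$ and $r^\beta\sin\beta\theta$ with $\beta=\frac12,\frac32,\dots$, and the theorem follows. In the rest of this section we assume $h\ge4$ and $\R^N=H$.

For functions on a spherical domain, and for $w\in\cH$, we set
$$B(u,u')=\int(\nabla u\cdot\nabla u'-\lambda uu'),\qquad B(u)=B(u,u),\qquad Q(w)=\sum_iB(w_i).$$
A {\it solution} will mean a solution of $\Delta_Su+\lambda u=0$. Since $B\ge0$ on $H^1_0(\Omega_i)$, an $H^1$ solution in $\Omega_i$ minimizes $B$ among the functions with the same trace. A proper subdomain of $\Omega_i$ cut out by hyperplanes has first eigenvalue larger than $\lambda$, so the maximum principle holds there.

\subsection{An inequality on a single interface}

Let $\Gamma=\Gamma_{12}\cap S$, let $G$ be the group of permutations of $\{3,\dots,h\}$, and let
$$\cD=\Big\{f\in C_c^\infty(\Gamma):\ \sum_{\pi\in G}f\circ\pi=0\Big\}.$$
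Since $v_1$ is $G$--invariant, $B$ is coercive on the elements of $H^1_0(\Omega_1)$ with zero $G$--average. So for $f\in\cD$ there is a unique solution $Ef\in H^1(\Omega_1)$ which has zero $G$--average, equals $f$ on $\Gamma$ and vanishes on the rest of $\partial\Omega_1$. The operator $E$ commutes with $G$. For $l\ge3$ we define the symmetric forms
$$J_l(f,g)=-B(Ef,(Eg)\circ\sigma_{2l}),\qquad\cA(f,g)=B(Ef,Eg)-\frac12\sum_{l=3}^hJ_l(f,g).$$
The form $\cA$ is $G$--invariant. We begin with the reflection positivity of $J_l$.

\begin{lemma}\label{rp}
$J_l(f,f)\ge0$ for every $f\in\cD$.
\end{lemma}
\begin{proof}
let $u=Ef$ and $u'=u\circ\sigma_{2l}$. The function ${\rm sign}(x_2-x_l)(u-u')$ belongs to $H^1(\Omega_1)$ and has the same trace as the solution $u+u'$. Hence $B(u+u')\le B(u-u')$, that is, $B(u,u')\le0$.
\end{proof}

\begin{lemma}\label{decouple}
Let $w\in\cH$. For $i\ne j$ choose $\pi$ with $\pi(1)=i$ and $\pi(2)=j$, and let $f_{ij}$ be the trace of $w_i\circ\pi$ on $\Gamma$. If all the $f_{ij}$ belong to $\cD$, then
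$$Q(w)\ge\sum_{i\ne j}\cA(f_{ij},f_{ij}).$$
\end{lemma}
\begin{proof}
the solution $\phi_{ij}=(Ef_{ij})\circ\pi^{-1}$ in $\Omega_i$ does not depend on the choice of $\pi$. The sum $\sum_j\phi_{ij}$ has the same trace as $w_i$. Thus
\begin{equation}\label{split}
Q(w)\ge\sum_{i\ne j}B(\phi_{ij})+2\sum_{i<j<l}\big[B(\phi_{ij},\phi_{il})+B(\phi_{jl},\phi_{ji})+B(\phi_{li},\phi_{lj})\big].
\end{equation}
Consider the triple $1,2,3$. Let $\rho$ be the cycle $1\to2\to3\to1$, and let $a,b,c$ be the traces on $\Gamma$ of $w_1$, $w_2\circ\rho$, $w_3\circ\rho^2$. We have $\rho^2=\sigma_{23}\sigma_{12}$, the reflection $\sigma_{12}$ fixes $\Gamma$, and $w_1=-w_3$ on $\Gamma_{13}$. Hence $\phi_{13}=-(Ec)\circ\sigma_{23}$, and $B(\phi_{12},\phi_{13})=J_3(a,c)$. By cyclic symmetry the contribution of this triple to \eqref{split} is
$$2J_3(a,c)+2J_3(b,a)+2J_3(c,b)\ge-J_3(a,a)-J_3(b,b)-J_3(c,c).$$
Here we have applied Lemma \ref{rp} to $a+b+c$. The same bound holds for every triple. Each interface $\Gamma_{ij}$ then contributes $2B(Ef_{ij})-\sum_lJ_l(f_{ij},f_{ij})=2\cA(f_{ij},f_{ij})$.
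\end{proof}

\begin{prop}\label{face}
There is a bounded function $\theta$, positive almost everywhere on $\Gamma$, such that $\cA(f,f)\ge\int_\Gamma\theta f^2$ for every $f\in\cD$.
\end{prop}
\begin{proof}
call a function {\it odd} if it changes sign under $\sigma_{34}$. Put $O=\Omega_1\cap\{x_3>x_4\}$ and $\Gamma^+=\Gamma\cap\{x_3>x_4\}$. For odd $f$, the function $Ef$ is odd and is determined by a Dirichlet problem in $O$. So $E$ extends, continuously for the uniform norm, to the odd data which are smooth in $\Gamma$, continuous in $\overline\Gamma$ and zero on its boundary. For such data let
$$Ff=Ef+\frac12\sum_{l=3}^h(Ef)\circ\sigma_{2l},\qquad\cL f=\partial_\nu Ff|_\Gamma,$$
where $\nu$ is the outer normal to $\Omega_1$. The solution $Ff$ is odd. It equals $f$ on $\Gamma$ and $\frac12f\circ\sigma_{2l}$ on $\Gamma_{1l}$. For odd $f,g$ with compact support, $\cA(f,g)=\int_\Gamma f\,\cL g$.

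\smallskip
{\it Step 1: if $f$ is odd, $f\ge0$ on $\Gamma^+$ and $f(x_0)=0$ at some $x_0\in\Gamma^+$, then $\cL f(x_0)\le0$.}

We have $u=Ef\ge0$ in $O$. For $l\ge5$ the reflection $\sigma_{2l}$ preserves $O$, so $u\circ\sigma_{2l}\ge0$ in $O$. Consider the two remaining terms,
$$\chi=u\circ\sigma_{23}+u\circ\sigma_{24}\qquad\mbox{in }O'=\Omega_1\cap\{x_2>x_3>x_4\}.$$
On $\{x_3=x_4\}$ they cancel. On $\{x_2=x_3\}$ the first equals $u\ge0$ and the second vanishes. On $\partial O'\cap\partial\Omega_1$ both vanish, because $\overline{O'}$ meets neither $\Gamma_{13}$ nor $\Gamma_{14}$. Hence $\chi\ge0$, and so $Ff\ge0$ in $O'$. Near $x_0$ the domain $O'$ coincides with $\Omega_1$, and $Ff(x_0)=0$. The claim follows.

\smallskip
{\it Step 2: the odd function $g=2(x_3-x_4)q$ satisfies $\cL g>0$ on $\Gamma^+$.}

Consider the rotation field
$$Z=(x_3-x_4)(\partial_1-\partial_2)-(x_1-x_2)(\partial_3-\partial_4).$$
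The function $Zv_1$ is an odd solution. Its continuation across $\Gamma$ is even under $\sigma_{12}$, so $\partial_\nu Zv_1=0$ on $\Gamma$. By \eqref{q} the boundary values are as follows:
$$
\begin{array}{c|c|c|c}
 &\Gamma_{12}&\Gamma_{13}&\Gamma_{1l},\ l\ge5\\ \hline
Zv_1&2(x_3-x_4)q&(x_3-x_4+x_1-x_2)q&(x_3-x_4)q\\
Fg&2(x_3-x_4)q&(x_2-x_4)q&(x_3-x_4)q
\end{array}
$$
The interface $\Gamma_{14}$ does not meet $\overline O$. So $Zv_1-Fg$ equals $2(x_1-x_2)q>0$ on $\Gamma_{13}$, and it vanishes on the rest of $\partial O$. It is therefore positive in $O$. The Hopf lemma gives $\cL g=-\partial_\nu(Zv_1-Fg)>0$ on $\Gamma^+$.

\smallskip
{\it Step 3: a Picone inequality.}

Let $f\in C_c^\infty(\Gamma)$ be odd, and write $f=g\phi$ with $\phi$ smooth and even. Let $g_n=\eta_ng$, where the even cut--off functions $\eta_n\ge0$ exhaust $\Gamma$ and equal $1$ on the support of $\phi$. For $x_0\in\Gamma^+$ we apply Step 1 to $g_n(\phi-\phi(x_0))^2$. This gives
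$$\cL(f\phi)-2\phi\,\cL f+\phi^2\cL g_n\le0\qquad\mbox{on }\Gamma^+.$$
After multiplication by $g_n$ the left side is even, so we may integrate over $\Gamma$. The symmetry of $\cA$ yields $\cA(f,f)\ge\int_\Gamma f\phi\,\cL g_n$. Now $g_n\to g$ uniformly, and $g_n=g$ on any given compact set for large $n$. Hence $\cL g_n\to\cL g$ locally uniformly, and
$$\cA(f,f)\ge\int_\Gamma\frac{\cL g}{g}\,f^2.$$

{\it Step 4: conclusion.}

Let $\theta$ be the minimum of $1$ and of the functions $(\cL g/g)\circ\pi$, $\pi\in G$. The form $\cA(f,f)-\int\theta f^2$ is $G$--invariant. It is nonnegative on the functions which change sign under some transposition of $G$. Given $f\in\cD$, diagonalize this form, with respect to $L^2(\Gamma)$, on the span of the functions $f\circ\pi$. Each eigenspace is $G$--invariant and has no nonzero fixed vector. So some transposition acts nontrivially on it, and it contains a vector which changes sign under that transposition. Thus all the eigenvalues are nonnegative.
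\end{proof}

\subsection{Rotations and translations}

Permutations act on $\cH$ and on Jacobi fields by $(\pi w)_{\pi(i)}=w_i\circ\pi^{-1}$. Let
$$X=(x_2-x_3)\partial_1+(x_3-x_1)\partial_2+(x_1-x_2)\partial_3.$$

\begin{lemma}\label{rot}
Let $w\in\cH$ be alternating under the permutations of $\{1,2,3\}$ and invariant under those of $\{4,\dots,h\}$. Then $Q(w)\ge0$, with equality only if $w$ is a multiple of $XV$.
\end{lemma}
\begin{proof}
the spherically convex domain
$$\Theta=S\cap\{x_1>x_2>x_3,\ \ x_4>x_j\mbox{ for }j\ge5\}$$
meets only the cells $D_1$ and $D_4$. Let $u_w\in H^1(\Theta)$ be equal to $w_1$ in $D_1$ and to $-w_4$ in $D_4$. By the symmetries, $u_w$ determines $w$, and $Q(w)=6(h-3)B(u_w)$. Moreover $u_w$ vanishes on the wall $\{x_2=x_3\}$ and on $\partial\Theta\cap\overline{D_4}$. On $\Gamma_{4j}$ this is because both $w_4=w_j$ and $w_4=-w_j$ hold there.

The field $XV$ has the same symmetries. By reflection, the solution $u_{XV}$ has zero normal derivative on the remaining part of $\partial\Theta$. We claim that it is positive. In $\Omega_1\cap\{x_2>x_3\}$, by \eqref{q}, the boundary values of $Xv_1$ are $2(x_2-x_3)q$ on $\Gamma_{12}$, $(x_2-x_3)q$ on $\Gamma_{1j}$ for $j\ge4$, and zero elsewhere. In $\Omega_4\cap\{x_1>x_2>x_3\}$, the boundary values of $-Xv_4$ are $(x_2-x_3)q$ on $\Gamma_{14}$ and zero elsewhere. The maximum principle proves the claim.

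Hence $u_{XV}$ is the first eigenfunction of this mixed problem in $\Theta$. The first eigenvalue is therefore $\lambda$, and it is simple.
\end{proof}

\begin{lemma}\label{gap}
Let $\psi\ne0$ be harmonic in $D_1$, locally Lipschitz in $\overline{D_1}$, zero on $\partial D_1$, and homogeneous of degree at most $\alpha+1$. Then $\psi$ is a multiple of $v_1$.
\end{lemma}
\begin{proof}
if not, $\psi$ has degree $\alpha+s$ with $0<s\le1$. The functions $v_1$ and $\psi$ are Dirichlet eigenfunctions of $-\Delta+x\cdot\nabla$ in $D_1$, with eigenvalues $\alpha$ and $\alpha+s$. For $\xi=\psi/v_1$ and $d\mu=v_1^2e^{-|x|^2/2}dx$ this gives
$$\int\xi\,d\mu=0,\qquad\int|\nabla\xi|^2d\mu=s\int\xi^2d\mu.$$
Since $D_1$ is convex, the ground state $v_1$ is log--concave \cite[Section 6]{bl}. Thus $M=-\nabla^2\log v_1\ge0$. The variance inequality of Brascamp and Lieb \cite[Theorem 4.1]{bl} gives
$$\int|\nabla\xi|^2d\mu\le\int\xi^2d\mu\le\int(I+2M)^{-1}\nabla\xi\cdot\nabla\xi\,d\mu.$$
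So $\nabla\xi=0$ wherever $M$ is definite.

At the unit vector of the axis of $D_1$, the matrix $M$ has the radial eigenvalue $\alpha$ and the trace $|\nabla\log v_1|^2=\alpha^2$. Its other eigenvalues are equal, by symmetry, and they are positive because $\alpha>1$. Hence the analytic function $\xi$ is constant. This contradicts $s>0$.
\end{proof}

We shall use the following regularity theorem \cite{mitrea}. {\it Let $\omega$ be a differential form on a bounded convex domain, with $\omega$, $d\omega$, $d^*\omega\in L^2$ and with vanishing tangential trace in the weak sense. Then $\omega\in H^1$.}

\begin{lemma}\label{transl}
Let $b\mapsto\varphi^b$ be a linear map from $H$ to the homogeneous Jacobi fields of degree $\beta\le\alpha$, such that $\varphi^{\pi b}=\pi\varphi^b$ for all $\pi$. Then $\varphi^b=c\,b\cdot\nabla V$ for a constant $c$.
\end{lemma}
\begin{proof}
we may assume $\beta\ge0$. Define a $1$--form $Y$ in $D_1$ by $Y(b)=\varphi^b_1$. Its components are harmonic and locally in $H^1$. By the equivariance, its harmonic continuation across $\Gamma_{1j}$ satisfies $\sigma_{1j}^*Y=-Y$. So both the tangential part of $Y$ and the function $u={\rm div}\,Y$ vanish on $\Gamma_{1j}$.

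We first show that $u=0$. Near the unit sphere $u$ is in $L^2$, and $|u|\le C/\dist(\cdot,\Sigma)$ by interior estimates. Describe the wedge $\{x_1>x_j,\ x_1>x_l\}$ by polar coordinates $r_{jl}>0$, $|\theta_{jl}|<\pi/3$. The function
$$\Xi=\sum_{1<j<l}r_{jl}^{-5/4}\cos(5\theta_{jl}/4)$$
is harmonic in $D_1$, and $\Xi\ge c\dist(\cdot,\Sigma)^{-5/4}$ there. For $\delta>0$ the functions $(\pm u-\delta\Xi)^+$, extended by zero, are therefore subharmonic in an annulus around $S$. They are bounded in $L^1$ independently of $\delta$. By the mean value inequality $u$ is bounded near $S$. Its restriction then belongs to $H^1_0(\Omega_1)$ and has the eigenvalue $(\beta-1)(\beta+N-3)<\lambda$. Hence $u=0$.

Next let $\omega=dY$. It is closed, and it is co--closed because $Y$ is harmonic and $u=0$. Its tangential trace vanishes in the weak sense, since that of $Y$ does. We multiply $\omega$ by a radial cut--off function and apply the regularity theorem in $D_1\cap B_2$. This shows that $\omega\in H^1$ near $S$. Consequently the tuples
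$$\omega^{a\wedge b}=\partial_a\varphi^b-\partial_b\varphi^a,\qquad a,b\in H,$$
restrict to elements of $\cH$. They solve the eigenvalue equation away from $\Sigma$, hence weakly, with the eigenvalue $(\beta-1)(\beta+N-3)<\lambda$. For $a=e_1-e_2$ and $b=e_1-e_3$, Lemma \ref{rot} forces $\omega^{a\wedge b}=0$. The permutations of this bivector span $\Lambda^2H$. Thus $\omega=0$.

It follows that $Y=d\psi$, where $\psi=Y(x)/(\beta+1)$. This function is harmonic, has degree $\beta+1$ and vanishes on $\partial D_1$. By Lemma \ref{gap}, $Y=c\,dv_1$. The other cells follow by equivariance.
\end{proof}

\noindent{\bf Proof of Theorem \ref{nondeg}:} the Jacobi fields of degree $\beta$ form a finite dimensional representation of the symmetric group. Their restrictions to $S$ satisfy $Q\le0$. It suffices to consider an irreducible subrepresentation $\mathcal E$.

Assume first that, for every $\varphi\in\mathcal E$, the trace of $\varphi_1$ on $\Gamma$ has zero $G$--average. Take permutation--invariant cut--off functions $\eta_n$, vanishing near $\Sigma$, such that $\eta_n\varphi\to\varphi$ in $\cH$. We apply Lemma \ref{decouple} and Proposition \ref{face} to $\eta_n\varphi$ and pass to the limit:
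$$0\ge Q(\varphi)\ge\sum_{i\ne j}\int_\Gamma\theta f_{ij}^2.$$
So all the traces of $\varphi$ vanish, and then $\varphi_i=c_iv_i$. The $c_i$ are equal, since the normal derivatives match on $\Gamma_{ij}$.

In the opposite case, we average over $G$ and then apply $1-\sigma_{12}$, which doubles the trace on $\Gamma$. We obtain a nonzero $\varphi\in\mathcal E$ which is $G$--invariant and satisfies $\sigma_{12}\varphi=-\varphi$. Then $e_1\wedge e_2\mapsto\varphi$ extends to an equivariant map from $\Lambda^2\R^h$ onto $\mathcal E$. Now $\Lambda^2\R^h\cong H\oplus\Lambda^2H$, and both summands are irreducible. If $\mathcal E\cong H$, it consists of translations by Lemma \ref{transl}. If $\mathcal E\cong\Lambda^2H$, the image of $(e_1-e_2)\wedge(e_1-e_3)$ is a nonzero multiple of $XV$ by Lemma \ref{rot}. Then $\mathcal E$ consists of rotations.\hfill\rule{2mm}{2mm}

\section{Regularity of the free boundary}\label{reg}

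\begin{teo}\label{main}
There are $\gamma,\eps_0,C>0$, depending only on $N$ and $k$, with the following property. Let $2\le h\le\min\{k,N+1\}$ and $0<\eps\le\eps_0$. Assume that
$$U\in\cS_\eps(B_1),\qquad d(U,V^h)\le\eps\quad\mbox{in }B_1.$$
Then:
\begin{itemize}
\item[(i)] $u_i\equiv0$ in $B_{1/2}$ for $i>h$, and there is a diffeomorphism $\Phi$ of $B_{1/2}$ onto its image such that
$$\|\Phi-{\rm Id}\|_{C^{1,\gamma}(B_{1/2})}\le C\eps,\qquad\{u_i>0\}\cap B_{1/2}=\Phi^{-1}(D_i)\quad(i\le h);$$
\item[(ii)] at each $z_0\in B_{1/2}$ of multiplicity $m\ge2$ there are $c>0$ and an orthogonal matrix $R$ such that, after relabelling the densities,
$$U(z_0+z)=c\,V^m(Rz)+O(|z|^{\alpha_m+\gamma}).$$
\end{itemize}
\end{teo}

The existence of a point of multiplicity $h$ is part of the conclusion. In particular, by Lemma \ref{distance}, the theorem applies to the minimizer of the Dirichlet energy for all boundary data uniformly close to $V^h$.

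\begin{coro}
Let $U\in\cS_\Lambda$ near $z_0$. Assume that $t_nU(z_0+r_n\cdot)\to V^h$ uniformly in $B_1$, for some $t_n>0$ and $r_n\to0$. Then the blow--up of $U$ at $z_0$ is unique. Near $z_0$ the free boundary is $C^{1,\gamma}$--diffeomorphic to that of $V^h$, and the points of multiplicity $m\le h$ form a $C^{1,\gamma}$ manifold of dimension $N+1-m$.
\end{coro}

Indeed the theorem applies to the rescaled state for large $n$, and $z_0$ has multiplicity $h$ because $u_1,\dots,u_h$ are present in $B_{r_n}(z_0)$ for all large $n$.

We shall prove Theorem \ref{main} under the more general hypothesis
\begin{equation}\label{hyp}
U\in\cS_\eps(B_1),\qquad W\in\cF_h(K),\qquad d(U,W)\le\eps\quad\mbox{in }B_1.
\end{equation}
The constants, except $\gamma$, may then depend on $K$. For a rigid motion $g$ we write $|g-{\rm Id}|$ for the supremum of $|g(z)-z|$ in $B_1$.

\subsection{Decay along the spine}

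\begin{lemma}\label{linearize}
Let $W_n\to W$ in $\cF_h(K)$ and $U_n\in\cS_{\Lambda_n}(B_1)$. Assume that $d(U_n,W_n)\le\eps_n\to0$ and $\Lambda_n/\eps_n\to0$. Then, along a subsequence, $(\widehat u_{i,n}-\widehat w_{i,n})/\eps_n$ converges locally uniformly in $D_i\cap B_1$ to $\varphi_i$, where $\varphi$ is a Jacobi field with $|\varphi|\le1$. Near each point of $\Gamma_{ij}\cap B_1$ it converges uniformly to the harmonic continuation of $\varphi_i$.
\end{lemma}
\begin{proof}
on a compact subset of $D_i$ we have $u_{i,n}>0$ for large $n$. So the quotients are bounded by $1$ there, and their Laplacians tend to zero. This gives harmonic limits $\varphi_i$.

Take a small ball centered on $\Gamma_{ij}$, in which $\widehat w_{i,n}=-\widehat w_{j,n}$ is harmonic. The functions $s_n=\eps_n^{-1}\sum_{l\ne i,j}u_{l,n}$ satisfy $0\le s_n\le1$ and $\Delta s_n\ge-o(1)$. They tend to zero off $\Gamma_{ij}$, hence locally uniformly by the mean value inequality. Put
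$$a_n=(\widehat u_{i,n}-\widehat w_{i,n})/\eps_n,\qquad b_n=-(\widehat u_{j,n}-\widehat w_{j,n})/\eps_n.$$
Then $\Delta a_n\le o(1)$, $\Delta b_n\ge-o(1)$ and $b_n-a_n=2s_n$. Their common $L^1$ limit, which is $\varphi_i$ in $D_i$ and $-\varphi_j$ in $D_j$, is therefore harmonic. The mean value inequalities for $a_n$ and $b_n$ make the convergence locally uniform.
\end{proof}

\begin{lemma}\label{step}
There are $\rho\in(0,1/8)$ and $\delta,\eps_1,C>0$ with the following property. Let $W\in\cF_h(K)$, $U\in\cS_{\delta\eps}(B_1)$ and $d(U,W)\le\eps\le\eps_1$ in $B_1$. Then there are $c>0$ and a rigid motion $g$ such that
$$|c-1|+|g-{\rm Id}|\le C\eps,\qquad d(U,cW\circ g)\le\rho^{\alpha+\gamma}\eps\quad\mbox{in }B_{2\rho}.$$
\end{lemma}
\begin{proof}
let $C_0$ be the constant of Corollary \ref{expansion}. Fix $\rho$ with $C_0(3\rho)^{\alpha+2\gamma}<\rho^{\alpha+\gamma}$, and take $C=4C_0$. Suppose that the assertion fails along a sequence with $\delta_n,\eps_n\to0$. We may assume $W_n\to W$. Let $\varphi$ be given by Lemma \ref{linearize}, and let $c,b,A$ be given by Corollary \ref{expansion}. Set
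$$\widetilde W_n(z)=(1+\eps_nc)\,W_n(e^{\eps_nA}z+\eps_nb),\qquad d_n=d(U_n,\widetilde W_n)/\eps_n.$$
The functions $d_n$ are uniformly bounded. In each $D_i$ they converge to $|\varphi-cW-(b+Az)\cdot\nabla W|$. By Lemma \ref{distance}, $\Delta d_n\ge-o(1)$. The mean value inequality on balls of radius $\rho$ gives $\limsup_n\sup_{B_{2\rho}}d_n\le C_0(3\rho)^{\alpha+2\gamma}$, a contradiction.
\end{proof}

\begin{prop}\label{decay}
Assume \eqref{hyp} with $\eps$ small. For every $|y|\le3/4$ there are $c_y>0$ and a rigid motion $g_y$ such that $|c_y-1|+|g_y-{\rm Id}|\le C\eps$ and
\begin{equation}\label{dec}
d(U,c_yW\circ g_y)(z)\le C\eps\,|z-\zeta(y)|^{\alpha+\gamma}\qquad\mbox{in }B_1.
\end{equation}
Here $\zeta(y)=(\xi(y),y)$ is the point of $H\times\{y\}$ which $g_y$ sends to the spine.
\end{prop}
\begin{proof}
let $r_j=\rho^j/8$ and $\eps'=C_1\eps$, with $C_1$ large. We construct $c_j$ and $g_j$, starting from $1$ and ${\rm Id}$, such that
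$$d(U,c_jW\circ g_j)\le\eps'r_j^{\alpha+\gamma}\qquad\mbox{in }B_{r_j}(\zeta_j),$$
where $\zeta_j$ is the point of $H\times\{y\}$ which $g_j$ sends to the spine. Given this inequality, we use $g_j$ as a change of coordinates, rescale the ball to $B_1$ and divide by $c_jr_j^\alpha$. The model remains in $\cF_h(K)$, and the distance is at most $\eps_j=\eps'r_j^\gamma/c_j$. The rescaled state lies in $\cS_{\eps r_j^2}\subset\cS_{\delta\eps_j}$. Lemma \ref{step} gives $c_{j+1}$ and $g_{j+1}$ with the required bound in $B_{2r_{j+1}}(\zeta_j)$, and with
$$|c_{j+1}-c_j|\le C\eps r_j^\gamma,\qquad|g_{j+1}(z)-g_j(z)|\le C\eps r_j^\gamma\,(r_j+|z-\zeta_j|).$$
These increments are summable, so $c_j$ and $g_j$ stay $C\eps$--close to $1$ and ${\rm Id}$. Moreover $|\zeta_{j+1}-\zeta_j|\le C\eps r_j^{1+\gamma}\le r_{j+1}$, which closes the induction.

Let $c_y$ and $g_y$ be the limits. Since $|\nabla W|\le C|x|^{\alpha-1}$, the states $c_jW\circ g_j$ and $c_yW\circ g_y$ differ by at most $C\eps r_j^{\alpha+\gamma}$ in $B_{r_j}(\zeta_j)$. This proves \eqref{dec} for $|z-\zeta(y)|\le1/16$. Elsewhere it follows from \eqref{hyp}.
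\end{proof}

\subsection{Straightening the free boundary}

We say that a map $\Psi$ with values in $H$ is {\it adapted} to $U$ if, at every point $z$ of its domain, $I(\Psi(z))=I_U(z)$, and $U(z)\ne0$ exactly when this set has one element. Vectors with the same set of maximal coordinates form a convex set. Hence adapted maps can be glued by a partition of unity.

\medskip
\noindent{\bf Proof of Theorem \ref{main}:} we assume \eqref{hyp} and argue by induction on $h$, for all $K$ at once. We shall construct an adapted map $\Psi$ in $B_{1/2}$ with $\|\Psi-\Pi\|_{C^{1,\gamma}}\le C\eps$. Then $\Phi(x,y)=(\Psi(x,y),y)$ satisfies (i). We may start from $h=1$, where $H=\{0\}$ and $w_1\ge1/K$. In that case $u_1>0$ and there is nothing to prove. For $h\ge2$ we set $L_y=\Pi\circ g_y$.

\smallskip
{\it Step 1: the affine maps $L_y$ are compatible.} We claim that
\begin{equation}\label{comp}
|L_y-L_{y'}|\le C\eps r^{1+\gamma}\quad\mbox{in }B_r(\zeta(y)),\qquad r=|\zeta(y)-\zeta(y')|.
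\end{equation}
We may assume $r\le1/8$. By \eqref{dec}, in this ball $u_i>0$ wherever $v_i\circ L_y$ or $v_i\circ L_{y'}$ exceeds $C\eps r^{\alpha+\gamma}$. Rescale the ball to $B_1$ and put $\eta=\eps r^\gamma$. We obtain affine maps $L,L'$, with $L(0)=0$, $|L'(0)|\le1$ and gradients $C\eps$--close to $\Pi$, such that
$$\{v_i\circ L>C\eta\}\cap\{v_j\circ L'>C\eta\}\cap B_1=\emptyset\qquad(i\ne j).$$
This forces $L'(0)\to0$ as $\eps\to0$. Indeed, for $b\in H\setminus\{0\}$ and $i\notin I(b)$, the cell $D_i$ meets some $D_j-b$ with $j\ne i$ near the origin.

So for each pair $i\ne j$ there is a fixed ball, centered on $\Gamma_{ij}$, whose images under $L$ and $L'$ stay in a compact subset of $D_i\cup\Gamma_{ij}\cup D_j$. There $v_i$ is comparable to $(x_i-x_j)^+$. Consider the affine functions $L_i-L_j$ and $L_i'-L_j'$. At no point of that ball is one larger than $C\eta$ and the other smaller than $-C\eta$. Both gradients have length $\sqrt2$, so the two functions differ by $O(\eta)$. This proves \eqref{comp}.

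Evaluating \eqref{comp} at $\zeta(y')$, we see that $\xi$ is $C\eps$--Lipschitz. Consequently
\begin{equation}\label{holder}
|\nabla L_y-\nabla L_{y'}|\le C\eps|y-y'|^\gamma.
\end{equation}

{\it Step 2: local charts.} For $z=(x,y)$ let $r(z)=|x-\xi(y)|$. We claim that there is $\tau>0$ with the following property. If $z=(x,y)\in B_{2/3}$ and $r=r(z)>0$, then (ii) holds in $B_{\tau r}(z)$, and there is an adapted map $\Psi^z$ in this ball with
\begin{equation}\label{chart}
|\Psi^z-L_y|\le C\eps r^{1+\gamma},\qquad|\nabla\Psi^z-\nabla L_y|\le C\eps r^\gamma,\qquad[\nabla\Psi^z]_{C^{0,\gamma}}\le C\eps.
\end{equation}
We use $g_y$ as a change of coordinates, translate along the spine, rescale by $r$ and divide by $c_yr^\alpha$. The point $z$ becomes $(p,0)$, with $1/2\le|p|\le2$. By \eqref{dec}, in the ball of radius $1/8$ around it the state is $C\eps r^\gamma$--close to the rescaled model, and it belongs to $\cS_{\eps r^2}$.

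Let $p^*$ be any point of the annulus $\{1/2\le|x|\le2\}$ of $H$. Set $I=I(p^*)$ and $m=\sharp I<h$. Choose $s\le1/32$ so that $x_l<x_i-s$ in $B_{4s}(p^*,0)$ for all $i\in I$, $l\notin I$. In this ball the cells are those of a simplicial junction of order $m$. By the boundary Harnack principle, $V^h$ is comparable to that junction in $B_{2s}(p^*,0)$. The model is invariant under the permutations of $I$. Thus, after an isometry and a dilation by $s$, it belongs to $\cF_m(K')$, where $K'$ depends only on $K$ and $p^*$.

Finitely many of the balls $B_{s/4}(p^*)$ cover the annulus. Let $\tau$ be the least of their radii, and choose one of them which contains $p$. The induction hypothesis applies in $B_s(p^*,0)$. Back in the original variables, it gives (ii) and an adapted map $(\Psi'_i)_{i\in I}$. Write $\ell$ for the mean of the components $(L_y)_i$ over $i\in I$. The map $\Psi'$ satisfies \eqref{chart} with $((L_y)_i-\ell)_{i\in I}$ in place of $L_y$. We set
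$$\Psi^z_i=\Psi'_i+\ell\quad(i\in I),\qquad\Psi^z_l=(L_y)_l\quad(l\notin I).$$
For small $\eps$ the components with $l\notin I$ are never maximal. This proves the claim.

\smallskip
{\it Step 3: gluing.} The function $r$ is $2$--Lipschitz. Take a Whitney covering of $\overline{B_{1/2}}\cap\{r>0\}$ by balls $B_{\tau r(z_a)/2}(z_a)$ whose doubles have bounded overlap. Let $\chi_a$ be a partition of unity subordinate to the doubles, with $|\nabla^j\chi_a|\le Cr^{-j}$ for $j\le2$. Define
$$\Psi=\sum_a\chi_a\Psi^{z_a}\quad\mbox{where }r>0,\qquad\Psi=0\quad\mbox{where }r=0.$$
This map is adapted where $r>0$. In particular the densities $u_i$ with $i>h$ vanish there, hence in all of $B_{1/2}$. By \eqref{dec} and the last assertion of Corollary \ref{expansion}, (ii) holds at $\zeta(y)$ with $m=h$. So $\Psi$ is adapted at these points too.

By \eqref{comp} and \eqref{holder}, the affine maps attached to overlapping balls differ there by $C\eps r^{1+\gamma}$, and their gradients by $C\eps r^\gamma$. Therefore $\Psi$ itself satisfies \eqref{chart} at the points of $B_{1/2}$ within distance $cr(z)$ of $z$. Using \eqref{comp} again, we see that $\Psi$ is differentiable at $\zeta(y)$, with gradient $\nabla L_y$.

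Finally take $z,z'$ with $r(z)\ge r(z')$. If $|z-z'|<cr(z)$, then $|\nabla\Psi(z)-\nabla\Psi(z')|\le C\eps|z-z'|^\gamma$ by the third bound in \eqref{chart}. Otherwise the same inequality follows from the second bound and \eqref{holder}. Hence $\|\Psi-\Pi\|_{C^{1,\gamma}(B_{1/2})}\le C\eps$.\hfill\rule{2mm}{2mm}

\section{Further consequences}\label{cons}

We now take $k=h$. For segregated boundary data in $H^{1/2}(\partial B_1)$, the Dirichlet energy has a unique segregated minimizer, and it belongs to $\cS_0(B_1)$ \cite{ctv}. For small $c\in\R^h$ let $U^c$ be the minimizer with data $(1+c_i)v_i$. By Lemma \ref{distance}, $d(U^c,V)\le|c|$.

Let $c\to0$ with $c/|c|\to t$. By Lemma \ref{linearize}, the quotients $(\widehat u^c_i-\widehat v_i)/|c|$ converge to a bounded Jacobi field $\varphi^t$. Near a point of $\Omega_i$ these quotients are harmonic up to the sphere. So $\varphi^t$ has the boundary values $(t_iv_i)$, and its series is obtained by expanding these values in the basis $\psi_m$.

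\subsection{Optimal partitions of the sphere}

We use Almgren's monotonicity formula \cite{gs,cl,tt}. {\it For a nonzero minimizer, the frequency $r\int_{B_r}|\nabla U|^2/\int_{\partial B_r}|U|^2$ is nondecreasing. Its limit at $r=0$ is the order of vanishing, and it is constant only if $U$ is homogeneous.}

\begin{teo}\label{sphere}
Let $2\le h\le N+1$. There is $\delta>0$ with the following property. If $\omega_1,\dots,\omega_h$ are disjoint nonempty open subsets of $S^{N-1}$ with $|\omega_i\setminus\Omega_i|\le\delta$, then
$$\max_i\lambda_1(\omega_i)\ge\alpha_h(\alpha_h+N-2).$$
Equality holds only if the partition is, up to null sets, an orthogonal image of $(\Omega_i)$.
\end{teo}
\begin{proof}
consider a sequence of partitions with $|\omega_i^n\setminus\Omega_i|\to0$ and $\lambda_1(\omega_i^n)\le\lambda$. We show that for large $n$ they are simplicial and all these inequalities are equalities.

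Let $\phi_i^n\ge0$ be first eigenfunctions, with the same $L^2(S)$ norm as $v_i$. Any weak $H^1$ limit lies in $H^1_0(\Omega_i)$ and has Rayleigh quotient at most $\lambda$. Hence $\phi_i^n\to v_i$ in $L^2(S)$. Let $U^{n,c}$ be the minimizer with data $(1+c_i)\phi^n_i$. By Lemma \ref{distance} it depends continuously on $c$, and $U^{n,c}\to U^c$ locally uniformly in $B_1$, uniformly in $c$.

For small $c\in H$ and large $n$ we apply Theorem \ref{main} in $B_{1/2}$. Near the origin, $U^{n,c}$ has exactly one point $(\xi^n(c),0)$ of multiplicity $h$ in $H\times\{0\}$. Let $(\xi(c),0)$ be the corresponding point of $U^c$. This point depends continuously on the state, as one sees by applying Theorem \ref{main} in a small ball around it. So the maps $\xi^n$ are continuous and converge uniformly to $\xi$.

By symmetry and integration by parts against $e^{-|z|^2/2}$, the vector $\int_{\Omega_i}v_i\nabla v_i$ is a positive multiple of the projection of $e_i$ on $H$. Thus, for $t\in H$, the term of degree $\alpha-1$ in $\varphi^t$ is $\kappa\,t\cdot\nabla V$, with a constant $\kappa>0$. On the other hand, divide \eqref{dec} for $U^c$ and $y=0$ by $|c|$ and pass to the limit. The same term is then $-(\lim\xi(c)/|c|)\cdot\nabla V$. Therefore
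$$\xi(c)=-\kappa c+o(|c|).$$
On a small fixed sphere of $H$ we thus have $\xi^n(c)\cdot c<0$ for large $n$. By Brouwer's theorem, $\xi^n(c)=0$ for some $c$ inside it.

For this $c$, the frequency of $U=U^{n,c}$ at the origin tends to $\alpha$, by Theorem \ref{main}(ii). Comparison with the $\alpha$--homogeneous extension of the boundary data gives
$$\int_{B_1}|\nabla U|^2\le\sum_i\frac{\alpha^2+\lambda_1(\omega_i^n)}{2\alpha+N-2}\int_{\partial B_1}u_i^2\le\alpha\int_{\partial B_1}|U|^2.$$
So the frequency is constant, and $\lambda_1(\omega_i^n)=\lambda$ for all $i$. The state $U$ is homogeneous, hence equal to its leading term, which is a multiple of $V\circ R$. Thus $\omega_i^n$ contains $R^{-1}\Omega_i$ up to a null set. Since the $\omega_i^n$ are disjoint, the assertion follows.
\end{proof}

\subsection{Junctions with convex cells}

Let $V'\in\cS_0(\R^N)$ be homogeneous. We call it {\it stable} if, for small $\eps$, every $U\in\cS_0(B_1)$ with $d(U,V')\le\eps$ satisfies
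$$\{u_i>0\}\cap B_{1/2}=\Phi^{-1}(\{v_i'>0\})\qquad\mbox{for all }i,$$
for some map $\Phi$ with $\|\Phi-{\rm Id}\|_{C^1(B_{1/2})}\le C\eps$.

\begin{teo}\label{converse}
Assume that the positivity sets of $V'$ are $h\ge2$ convex polyhedral cones whose closures cover $\R^N$. Then $V'$ is stable if and only if $h\le N+1$ and $V'$ equals $V^h$ up to an orthogonal map and a positive factor.
\end{teo}
\begin{proof}
one implication is Theorem \ref{main}. For the other we write $V,D_i,\alpha$ for the given state, its cells and its degree. At a generic point of a facet of $D_i$ only one other density $v_j$ is present. There $v_i-v_j$ is harmonic, hence odd under the reflection $\sigma$ in that facet. By analyticity $v_j=v_i\circ\sigma$ in the convex set $D_j\cap\sigma D_i$. Both functions are positive exactly in their cells, so $D_j=\sigma D_i$. In particular all the closed cells contain the same maximal linear subspace $T$, and $V$ is constant along $T$. Let $n=N-\dim T$.

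Let $\Sigma$ be the union of the faces of codimension two. The definition of Jacobi fields, their series, Lemma \ref{linearize} with $W_n=V$, and the construction of $\varphi^t$ use only that adjacent densities are mirror images. So they apply to the present state.

Fix a unit vector $t\in\R^h$. Let $\Phi_\eps$ be the maps given by the stability for $U^{\eps t}$. Along a subsequence, $(\Phi_\eps-{\rm Id})/\eps$ converges to a Lipschitz field $Y$. If $z$ is a point of an open facet near the origin, then $U^{\eps t}$ vanishes at $\Phi_\eps^{-1}(z)$. By Lemma \ref{linearize}, $\varphi^t(z)=Y(z)\cdot\nabla V(z)$. Thus $\varphi^t-Y(0)\cdot\nabla V=O(|z|^\alpha)$ on the facets. If the first term of the series of this field had degree less than $\alpha$, it would vanish on the facets. It would then give a Dirichlet eigenvalue of some $\Omega_i$ below $\lambda$, which is impossible. So the only term of $\varphi^t$ of degree less than $\alpha$ is a translation.

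Suppose that $(t_iv_i)$ is orthogonal in $L^2(S)$ to the translations. This amounts to at most $n$ linear conditions on $t$. Then its expansion has no term of degree less than $\alpha$. Since $Q((t_iv_i))=0$, it is an eigenfunction, and this forces the $t_i$ to be equal. Hence $h-1\le n$.

Each cell has at least $n$ facets, and distinct facets have distinct neighbors. So $h=n+1$, every cell is a simplicial cone modulo $T$, and any two cells share a facet. The cells around a face of codimension two are successive mirror images, so their angles are equal. Any two of them intersect in a facet, which contains that face. They are therefore consecutive, and there are exactly three of them. Thus all the dihedral angles equal $2\pi/3$. This determines one cell up to an isometry, and the other densities are the mirror images of the first.
\end{proof}

\end{document}
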